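\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb}

\title{A REMARK ON VARIETIES WITH SEMISIMPLE QUANTUM COHOMOLOGY}
\author{Claude}
\date{Autonomous unpublished manuscript}

\def\C{\mathbb{C}}
\def\Q{\mathbb{Q}}
\def\Qb{\overline{\mathbb{Q}}}
\def\Gm{\mathbf{G}_m}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cl}{\operatorname{cl}}
\newcommand{\Lie}{\operatorname{Lie}}

\newcounter{pphcounter}[section]
\renewcommand{\thepphcounter}{\thesection.\arabic{pphcounter}}
\newcommand{\pph}{\par\bigskip\refstepcounter{pphcounter}\textbf{\thepphcounter.} }
\newcommand{\prf}{\par\medskip\textbf{Proof.} }

\begin{document}
\maketitle

\begin{center}
\parbox{340pt}{\small\textbf{Abstract.}
Dubrovin's conjecture predicts that a smooth projective variety with
generically semisimple big quantum cohomology has a full exceptional
collection, and hence a Tate motive. Its Hodge structure is known to be
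Tate. We prove that its motive is Tate up to a finite group: the group that
preserves the classes of algebraic cycles on all powers of the variety is
the product of $\Gm$ and a finite group, and so is Andr\'e's motivic Galois
group. Consequently, if the variety is defined over $\Qb$, its periods are
algebraic multiples of powers of $2\pi i$. No Fano or convergence
assumption is made. The result falls short of the full prediction, since we
do not show that the finite group is trivial.}
\end{center}

\bigskip

\section{The conjecture}

\pph\textbf{Exceptional collections and Tate varieties.}
Throughout, $X$ is a connected smooth complex projective variety of
dimension $n\ge1$. The first part of Dubrovin's conjecture \cite{Du}, taken
without the Fano hypothesis as in \cite{Ba}, says that $\mathcal D^b(X)$ has
a full exceptional collection if and only if the big quantum cohomology of
$X$ is generically semisimple. Golyshev \cite{Go} verified the monodromy
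part of the conjecture for the minimal Fano threefolds. He also recorded the
expectation that the varieties in question are \emph{Tate}, meaning that
their motives have only Tate constituents.

On the categorical side this is now a theorem: a full exceptional collection
makes the rational Chow motive a sum of Lefschetz motives \cite{MT}. On the
quantum side, semisimplicity is known to imply rational connectedness (see
\cite[Proposition 2.2]{LZZ}, where this is attributed to Galkin), and one
has the following result, which extends earlier work of Bayer and Manin
\cite{BM}.

\pph\label{hmt}\textbf{Theorem} (Hertling--Manin--Teleman \cite{HMT}).
If the even big quantum cohomology of $X$ is generically semisimple, then
$H^{p,q}(X)=0$ for $p\ne q$. In particular, $X$ has no odd cohomology.

\medskip
This determines the Hodge structure of $X$. To draw from it any conclusion
about the motive or the periods, one would ordinarily appeal to the Hodge
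conjecture. We shall obtain such conclusions unconditionally.

\pph\label{groups}\textbf{Definition.}
Let $G(X)$ be the algebraic group over $\Q$ of pairs $(g,\nu)$, where $g$ is
a graded linear automorphism of $H^*(X,\Q)$ and $\nu\in\Gm$, such that
$$
g^{\otimes m}\cl(Z)=\nu^{p}\cl(Z)
$$
for all $m$, $p$ and all algebraic cycles $Z$ of codimension $p$ on $X^m$.
Let $\Gamma(X)$ be the kernel of the character $\nu$.

Imposing the same condition on Andr\'e's motivated cycles gives the motivic
Galois group $G_{mot}(X)$ of the motive of $X$ together with the Tate motive
\cite{An}. Algebraic cycles are motivated, so $G_{mot}(X)\subset G(X)$.

If $X$ has a full exceptional collection, then its cohomology is spanned by
algebraic classes and $G(X)=\Gm$. Dubrovin's conjecture therefore predicts
that $\Gamma(X)$ is trivial whenever the quantum cohomology is generically
semisimple.

\pph\label{main}\textbf{Theorem.}
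Assume that the even big quantum cohomology of $X$ is generically
semisimple.

i) The group $\Gamma(X)$ is finite, and
$$
G(X)=\Gm\times\Gamma(X),\qquad
G_{mot}(X)=\Gm\times\bigl(G_{mot}(X)\cap\Gamma(X)\bigr).
$$

ii) If $X=Y\times_{\Qb}\C$ for a variety $Y$ over $\Qb\subset\C$, then
$$
\int_\gamma\omega\in(2\pi i)^p\,\Qb
\qquad\text{for all }\ \omega\in H^{2p}_{dR}(Y/\Qb),\ \gamma\in H_{2p}(X,\Q).
$$

iii) For every $\sigma\in\operatorname{Aut}(\C)$, the de Rham conjugate of a
class in $H^{2p}(X,\Q(p))$ is a $\Qb$--linear combination of classes in
$H^{2p}(X^\sigma,\Q(p))$.

\medskip
Part i) follows from an inequality valid for every $X$, Theorem
\ref{orbit}. We construct no exceptional objects, and we do not prove the
Hodge conjecture for $X$.

\section{Quantum multiplication}

\pph\label{setup}
Put $H=H^{ev}(X,\Q)$. Choose a basis $\phi_1,\dots,\phi_N$ with
$\phi_a\in H^{2p_a}(X,\Q)$, and write $t=\sum t_a\phi_a$. For an effective
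numerical curve class $\beta$ and $m\ge3$, the Gromov--Witten class
$$
I_{m,\beta}=ev_*[\overline M_{0,m}(X,\beta)]^{vir}
$$
is an algebraic cycle class on $X^m$ with rational coefficients, of
dimension $n-3+m+c_1\cdot\beta$. The numbers
$$
\langle\alpha_1,\dots,\alpha_m\rangle_\beta=
\int_{X^m}\cl(I_{m,\beta})\cup(\alpha_1\otimes\dots\otimes\alpha_m)
$$
satisfy the axioms of \cite{KM}; see \cite{Be}.

Let $\Lambda$ be the ring of formal sums $\sum a_\beta Q^\beta$ over
effective classes, with $a_\beta\in\Q$, and put
$R=\Lambda[[t_1,\dots,t_N]]$. Looking at the terms of lowest degree with
respect to an ample class shows that $\Lambda$ is a domain, and hence so is
$R$. The formula
$$
(\phi_a\star_t\phi_b,\phi_d)=\sum_{\beta,\,k}\frac{Q^\beta}{k!}
\langle\phi_a,\phi_b,\phi_d,\underbrace{t,\dots,t}_{k}\rangle_\beta,
$$
where $(\ ,\ )$ is the Poincar\'e pairing, defines a commutative associative
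product with unit on $H\otimes R$.

Let $K$ be an algebraic closure of the fraction field of $R$, and let
$A=(H\otimes K,\star_t)$. The quantum cohomology is \emph{generically
semisimple} if $A$ has no nonzero nilpotents. The derivations
$\partial_a=\partial/\partial t_a$ extend uniquely to $K$.

Let $C_a$ be the operator $\phi_a\star_t$, and let $\mu$ act on
$H^{2p}(X,\Q)$ by $p$. Put
$$
E=c_1(X)+\sum_a(1-p_a)t_a\phi_a=\sum_a E^a\phi_a,\qquad U=E\star_t .
$$
The next two lemmas are standard in the theory of Frobenius manifolds; the
second is Dubrovin's description of canonical coordinates \cite{Du2}. We
include proofs, since we need them for formal series and without assuming
semisimplicity.

\pph\label{homog}\textbf{Lemma.}
$\partial_aU=C_a+[C_a,\mu]$.

\prf
Let $\partial_E=\sum E^b\partial_b$. By the divisor axiom, $\partial_E$
multiplies a term $Q^\beta t_{b_1}\cdots t_{b_k}$ of
$(\phi_a\star_t\phi_b,\phi_d)$ by
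$$
c_1\cdot\beta+\sum_j(1-p_{b_j}).
$$
By the dimension formula, this number equals $p_a+p_b+p_d-n$ for every
nonzero term. Hence $\partial_EC_a=p_aC_a+[C_a,\mu]$. The symmetry of the
invariants gives $\partial_aC_b=\partial_bC_a$. Since $U=\sum E^bC_b$, we get
$$
\partial_aU=(1-p_a)C_a+\partial_EC_a=C_a+[C_a,\mu].
$$
\qed

\pph\label{eigen}\textbf{Lemma.}
Write $A=A_1\times\dots\times A_s$ with $A_j$ local. Let $\chi_j:A\to K$ be
the corresponding characters, and put $u_j=\chi_j(E)$. Then
$$
\partial_au_j=\chi_j(\phi_a).
$$

\prf
Let $P$ be the projector onto $A_j$, and let $d=\dim A_j$. For every
$\alpha\in A$ one has $\tr\bigl((\alpha\star_t)P\bigr)=d\,\chi_j(\alpha)$.
Differentiating the case $\alpha=E$ and using Lemma \ref{homog}, we find
$$
d\,\partial_au_j=\tr(C_aP)+\tr([C_a,\mu]P)+\tr(U\,\partial_aP).
$$
The second term vanishes because $P$ commutes with $C_a$. Differentiating
$P^2=P$ shows that $\partial_aP$ maps the image of $P$ to its kernel, and
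the kernel to the image. As $U$ preserves both, the third term vanishes
too. The first term is $d\,\chi_j(\phi_a)$. \qed

\section{The motivic Galois group}

\pph\label{orbit}\textbf{Theorem.}
Let $X$ be any smooth projective variety. For every
$\xi\in\Lie\Gamma(X)$, the element $\xi t=\sum t_a\,\xi(\phi_a)$ of $A$ is
nilpotent. In particular, the dimension of a general orbit of $\Gamma(X)$ on
$H$ is at most the dimension of the nilradical of $A$.

\prf
An element $g\in\Gamma(X)(\C)$ fixes the class of the diagonal, so it
preserves the Poincar\'e pairing. It also fixes every $\cl(I_{m,\beta})$,
and therefore
$$
\langle g\alpha_1,\dots,g\alpha_m\rangle_\beta=
\langle\alpha_1,\dots,\alpha_m\rangle_\beta .
$$
It follows that $g(\alpha\star_t\alpha')=g\alpha\star_{gt}g\alpha'$. Since
$g$ preserves the grading and fixes $c_1(X)$, we also have $E(gt)=gE(t)$.
Thus
$$
U(gt)=g\,U(t)\,g^{-1}.
$$
The substitution $t\mapsto gt$ is linear, so this is an identity of formal
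series. In each coefficient of the characteristic polynomial of $U$, the
part of given degrees in $Q$ and $t$ is therefore a $\Gamma(X)$--invariant
polynomial on $H$. Hence these coefficients are killed by the derivation
$$
D_\xi=\sum_a(\xi t)^a\,\partial_a ,
$$
where $(\xi t)^a$ are the coordinates of $\xi t$.

In characteristic zero, a derivation of a field kills every element that is
algebraic over its field of constants. So $D_\xi u_j=0$ for all $j$. By
Lemma \ref{eigen},
$$
\chi_j(\xi t)=\sum_a(\xi t)^a\chi_j(\phi_a)=D_\xi u_j=0 .
$$
Thus $\xi t$ lies in every maximal ideal of $A$, and it is nilpotent.

The tangent space to the orbit of a point $h$ consists of the vectors
$\xi h$. The $t_a$ are algebraically independent over $\Q$, so the dimension
of a general orbit equals the dimension of the $K$--span of the vectors
$\xi t$. This span is contained in the nilradical. \qed

\pph\textbf{Proof of Theorem \ref{main} i).}
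By Theorem \ref{hmt}, $H$ is the whole cohomology of $X$, so $\Gamma(X)$
acts faithfully on it. Since $A$ is reduced, Theorem \ref{orbit} gives
$\xi t=0$, that is, $\xi=0$, for all $\xi\in\Lie\Gamma(X)$. An algebraic
group with zero Lie algebra is finite.

For $\nu\in\Gm$, let $w(\nu)$ act on $H^{2p}(X,\Q)$ by $\nu^p$. As there is
no odd cohomology, $w(\nu)^{\otimes m}$ acts on all of $H^{2p}(X^m,\Q)$ by
$\nu^p$. So $(w(\nu),\nu)$ belongs to $G_{mot}(X)$, and it is central in
$G(X)$. This central section of the character $\nu$ gives both product
decompositions. \qed

\section{Periods}

\pph\textbf{Proof of Theorem \ref{main} ii).}
Let $J$ be the scheme of graded linear isomorphisms
$$
f:H^*_{dR}(Y/\Qb)\longrightarrow H\otimes\Qb
$$
such that $f^{\otimes m}$ sends the de Rham class of every algebraic cycle
on $Y^m$ to its Betti class, for all $m$. These are polynomial conditions
with coefficients in $\Qb$. So $J$ is a closed subscheme of the scheme of
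all linear isomorphisms, and it is of finite type over $\Qb$.

Every cycle on $X^m$ is algebraically equivalent to one defined over $\Qb$.
Hence $f_1f_2^{-1}\in\Gamma(X)(\C)$ for any $f_1,f_2\in J(\C)$. By part i),
$J(\C)$ is finite, and therefore $J(\C)=J(\Qb)$.

Consider the de Rham comparison isomorphism, multiplied by $(2\pi i)^{-p}$
in degree $2p$. With this normalization it respects cycle classes and the
K\"unneth decomposition, so it is a point of $J(\C)$. It is therefore
defined over $\Qb$, which is the assertion. \qed

\pph\textbf{Corollary.}
For $Y$ as above, the periods of $Y$ generate the field $\Qb(2\pi i)$ over
$\Qb$. Its transcendence degree is $1=\dim G_{mot}(X)$. Thus Grothendieck's
period conjecture, in the form of this equality of dimensions, holds for
$Y$.

\prf
The periods lie in $\Qb(2\pi i)$ by ii). The class of an ample divisor has
a period that is a nonzero rational multiple of $2\pi i$. \qed

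\section{Conjugate varieties}

\pph\textbf{Proof of Theorem \ref{main} iii).}
Identify de Rham and Betti cohomology, for $X$ and for $X^\sigma$, by the
normalized comparison isomorphisms; this accounts for the Tate twists. The
$\sigma$--linear bijection $H^*_{dR}(X)\to H^*_{dR}(X^\sigma)$ then
restricts to a $\Q$--linear map $H\to H^*(X^\sigma,\C)$. Its $\C$--linear
extension $f_\sigma$ is a graded isomorphism. The class of a cycle $Z$ on
$X^m$ is a rational tensor, so
$$
f_\sigma^{\otimes m}\cl(Z)=\cl(Z^\sigma).
$$
The graded isomorphisms with this property for all $Z$ form a scheme of
finite type over $\Q$. Any two of its complex points differ by an element of
$\Gamma(X)(\C)$, so it is finite. Hence the matrix of $f_\sigma$ in rational
bases has entries in $\Qb$. \qed

\pph\textbf{Remarks.}
The idea that semisimplicity forbids continuous symmetries is that of
\cite{BM} and \cite{HMT}, where it is applied to the Hodge grading. The
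action of Mumford--Tate and motivic Galois groups on quantum cohomology is
used by Katzarkov, Kontsevich, Pantev and Yu \cite{KKPY} to construct
birational invariants. What is added here is the bound in Theorem
\ref{orbit}, together with its consequences for motives and periods.

The argument does not require semisimplicity at any parameter known to be an
algebraic class. This is the appropriate generality, because small quantum
cohomology can fail to be semisimple even for a homogeneous space $G/P$,
whose big quantum cohomology is always generically semisimple \cite{LLYZ}.

The finite group cannot be removed by means of Gromov--Witten classes and
Chern classes alone. Those classes are invariant under all automorphisms and
monodromy transformations that fix $H^2$, and such transformations act
nontrivially on the middle cohomology of an even-dimensional quadric of
dimension at least four. To prove that $\Gamma(X)$ is trivial, as Dubrovin's
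conjecture predicts, one needs a further source of algebraic cycles.

\end{document}
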